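\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\pp}{\par\medskip\refstepcounter{equation}\noindent{\bf\theequation.}\ }
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\bH}{\mathbb H}\newcommand{\bL}{\mathbb L}
\newcommand{\bE}{\mathbb E}\newcommand{\bB}{\mathbb B}
\newcommand{\cV}{\mathcal V}\newcommand{\cS}{\mathcal S}\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\ECH}{{\rm ECH}}\newcommand{\CZ}{{\rm CZ}}\newcommand{\lk}{{\rm lk}}
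\newcommand{\ep}{\epsilon}

\title[Filtered lattice homology and ECH]{Filtered lattice homology and embedded contact homology of surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a normal surface singularity whose link $M$ is a rational homology sphere. To every decorated curve on it N\'emethi attached a filtration of the lattice homology of $M$, and a spectral sequence. We compare this filtration with the action filtration on the embedded contact homology (ECH) of the canonical contact structure of $M$.

Over $\Z/2$ the two filtrations have the same barcode, hence the same pages, whenever the curve is irreducible or the singularity is rational. For all curves and all singularities the first pages agree, and the ECH spectrum is given by a Riemann--Roch formula. The decoration turns out to be a rotation number. As an application we compute the knot filtered ECH of every algebraic knot from its semigroup, for all irrational rotation numbers above an explicit bound.

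The main tool is a Dehn refilling of Reeb orbits which does not change the holomorphic curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{What we prove}
Let $(X,o)$ be a normal surface singularity whose link $M$ is a rational homology sphere. Its lattice cohomology \cite{N08} is built from the sublevel sets of the Riemann--Roch function on the lattice of a resolution. In \cite{N23} N\'emethi filtered these sets by means of a curve germ $(C,o)\subset(X,o)$, whose branches are decorated by non-negative integers. He obtained a spectral sequence whose pages are invariants of the decorated pair. The construction is combinatorial, and it does not tell what these pages measure.

We show that they measure the periods of closed Reeb orbits. The decorated curve determines a limit of contact forms for the canonical contact structure $\xi$ of $M$, and the embedded contact homology of this limit is filtered by the action. {\bf If $C$ is irreducible, or if $(X,o)$ is rational, then the two spectral sequences have the same pages.} For an arbitrary pair we prove this for $E^1$ and, up to finitely many terms, for $E^\infty$. Throughout, the coefficient field is $\F=\Z/2$, and the two gradings of lattice homology are merged into the single grading of ECH.

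\subsection{Motivations}
Three questions lead to this comparison.

\medskip\noindent{\bf (I)} {\it Which Floer theory lies behind the filtration?}

Zemke proved that lattice homology is Heegaard Floer homology \cite{Z}. The Alexander filtrations of plumbed knots and links have lattice models too \cite{OSS,GN,BLZ}, and \cite{N23} proposes a comparison with them. On the other hand, Heegaard Floer homology is isomorphic to ECH \cite{T,KLT}. We will use these isomorphisms, but none of them carries information about the action.

\medskip\noindent{\bf (II)} {\it What is the decoration?}

N\'emethi's invariants change when one blows up the point where the strict transform of $C$ meets the exceptional curve. The decoration counts these blow ups. Hutchings' knot filtered ECH \cite{H16} also depends on a number besides the knot, namely on its rotation number as a Reeb orbit. We prove that the two parameters are the same, up to an explicit shift.

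\medskip\noindent{\bf (III)} {\it How can one compute filtered ECH?}

Most explicit computations rely on a global torus or circle action. The closest ones to ours concern concave toric domains \cite{CCFHR}, their lens space analogues \cite{Tr}, and prequantization bundles \cite{NW1}. Riemann--Roch expressions for ECH capacities of convex toric domains are due to Wormleighton \cite{Wo}. Knot filtered ECH was computed by Hutchings for the unknot, and by Nelson and Weiler for the torus knots $T(p,q)$ with rotation number $pq+\delta$, in a range of degrees which depends on $\delta$ \cite{NW2,NW3}. The introduction of \cite{NW3} points out that the computation in all degrees for a fixed $\delta$ is open. The manifolds of the present note may have arbitrarily many Seifert pieces, and the knots arbitrarily many Puiseux pairs.

\subsection{The main results, precise statements}

\pp Fix a good resolution with graph $\Gamma$ and exceptional curves $\{E_i\}_{i\in\cV}$. Let $L\subset L'$ be its lattice and the dual lattice, with $(E_i^*,E_j)=-\delta_{ij}$. Let $L'_h$ be the coset of $h\in L'/L=H_1(M,\Z)$, and let $\chi(\ell)=-(\ell,\ell-Z_K)/2$ be the Riemann--Roch function. Take
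$$s=\textstyle\sum_i n_iE_i^*\neq0\quad(n_i\in\R_{\geq0}),\qquad d(\ell):=-(s,\ell).$$
A decorated curve gives such an $s$: here $n_i$ is the number of branches meeting $E_i$, on a resolution prescribed by the decoration \cite[\S2.3]{N23}.

For $n\in\chi(L'_h)+\Z$ let $S_n$ be the union of the unit cubes with vertices in $L'_h\cap\{\chi\leq n\}$. Let $S_n^{\geq t}$ consist of those cubes on which $d\geq t$. Put
\begin{equation}\label{eq:H}
\bH^{<t}(s,h):=\bigoplus_{n,q}H^q(S_n,S_n^{\geq t};\F),\qquad \deg=2n-q.
\end{equation}
The restrictions from $S_n$ to $S_{n-1}$ define the action of $U$. As $t$ grows, these groups form a persistence module. For integral $n_i$ its spectral sequence is dual to the one in \cite[\S5.2]{N23}, taken over $\F$, up to a translation of $n$ and $d$. The page $E^k$ has one generator for each finite endpoint of each bar of length at least $k$.

If all $n_i>0$, then the symplectic plumbing with areas $n_i$ induces a contact form $\lambda_s$ on $M$, with corners along the plumbing tori. We write $\ECH^{<t}(s,h)$ for its ECH below action $t$ in the class $h$, graded by the rational ECH index. This extends by continuity to all $s$, see \ref{ss:def}. The levels $t$ are always taken outside a discrete set of critical values. Let $\zeta_n\in\ECH_{2n}(M,\xi,h)$, $n\geq\min\chi|_{L'_h}$, be the non-zero class divisible by all powers of $U$. The ECH spectrum $c_n(s,h)$ is the infimum of the levels at which $\zeta_n$ is represented.

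\begin{theorem}\label{th:main} Let $\Gamma$, $s$ and $h$ be as above.

(a) Assume that only one $n_i$ is non-zero, as happens for an irreducible curve with any decoration. Then $\ECH^{<t}(s,h)\simeq\bH^{<t}(s,h)$ as graded $\F[U]$--modules for every $t$, and the two persistence modules have the same graded barcode.

(b) Assume that $\Gamma$ is rational. Then, for every $s$ and on every bounded range of levels, $\ECH^{<t}(s,h)$ and $\bH^{<t}(s,h)$ are isomorphic persistence modules of graded $\F[U]$--modules.

(c) For every $\Gamma$ and $s$ the two filtrations have isomorphic $E^1$ pages, and
\begin{equation}\label{eq:spec}
c_n(s,h)=\max\{\,-(s,\ell)\ :\ \ell\in L'_h,\ \chi(\ell)\leq n\,\}.
\end{equation}
\end{theorem}

The spaces $S_n$ are contractible for $n\gg0$. Hence, by (\ref{eq:spec}), the one-sided theta series $PE_\infty$ of \cite[\S6]{N23} is, up to finitely many terms and a monomial factor, the generating series $\sum_nT^{c_n}Q^n$ of the ECH spectrum.

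\pp\label{pp:knot} Next let $C$ be irreducible. Let $E_{v_0}$ be the curve which meets its strict transform $\tilde C$ in the minimal good embedded resolution (with non-empty exceptional set), and put $m_C=-(E_{v_0}^*,E_{v_0}^*)$. The link $K$ of $C$ is a circle fiber over $E_{v_0}$, hence a transverse knot.

Take a nondegenerate contact form for $\xi$ having $K$ as an elliptic orbit, with irrational rotation number $\theta$ in the rational Seifert framing. Hutchings filters the ECH complex by $\cF(K^m\alpha)=m\theta+\lk(\alpha,K)$, where $\alpha$ does not contain $K$. The resulting groups $\ECH^{\cF\leq t}(M,K,\theta)$, which we take in the class $h=0$, do not depend on the form \cite{H16,We}.

For coprime $p>0$ and $q\geq0$, let $E_{p,q}$ be the toric divisor over $E_{v_0}\cap\tilde C$ with weight $p$ on $E_{v_0}$ and weight $q$ on $\tilde C$; in particular $E_{1,0}=E_{v_0}$. Put
$$\theta_0=m_C+q/p,\qquad s(\theta_0)=E^*_{p,q}/p .$$
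N\'emethi's decoration $b$ corresponds to $s(m_C+b)$.

\begin{theorem}\label{th:knot}
Let $\theta>0$ be irrational and $\rho>\max\{\theta/\theta_0,\theta_0/\theta\}$. Then $\ECH^{\cF\leq t}(M,K,\theta)$ and $\bH^{<t}(s(\theta_0),0)$ are multiplicatively $\rho$--interleaved persistence modules of graded vector spaces.

Thus N\'emethi's barcode with decoration $b$ is the limit of Hutchings' barcodes as $\theta\to m_C+b$. For every irrational $\theta>m_C$, Hutchings' barcode is the limit of the lattice barcodes as $\theta_0\to\theta$.
\end{theorem}

\begin{corollary}\label{cor:alg}
Let $K\subset S^3$ be the link of a plane branch with semigroup $\cS_C$, and let $\theta>m_C$ be irrational. List the set $\cS_C+\Z_{\geq0}\theta$ as $N_0<N_1<\cdots$. Then $\ECH_j^{\cF\leq t}(S^3,K,\theta)$ is $\F$ if $j=2n\geq0$ and $t\geq N_n$, and it is zero otherwise.
\end{corollary}

For $T(p,q)$ one has $m_C=pq$, so this includes the computation left open in \cite{NW3}.

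\pp All these statements follow from one result, the Box Theorem \ref{th:box}. Linking numbers with the circle fibers filter the ECH complex by $L'_h$. We prove that the subquotient over any rectangular box has the same homology as the corresponding subquotient of the lattice complex.

We never compute the ECH differential. Instead, we cut out many fibers and refill them along nearly meridional slopes. This is a birational modification of the symplectization, so it preserves holomorphic curves. With suitable slopes, the box becomes a recognizable part of the {\it unfiltered} ECH of the new manifold. That manifold is again a singularity link, so Zemke's theorem applies to it.

Linking filtrations on ECH appear in \cite{Sp,H16}. The behaviour of ECH under Dehn filling is studied by other methods in \cite{CGH,Br}. Our refilling is a contact cut in the sense of Lerman \cite{Le}.

\section{Preliminaries. Notation and quoted results}

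\subsection{Resolution graphs}
We refer to \cite{N22} for this subsection. The graph $\Gamma$ is a negative definite tree of rational curves. We put $e_i=(E_i,E_i)$ and $E_J=\sum_{i\in J}E_i$, and $Z_K$ is defined by $(Z_K,E_i)=e_i+2$. The $E_i$--coefficient of a cycle $\ell$ is denoted by $\ell_i$, and cycles are ordered coefficientwise. One has
\begin{equation}\label{eq:chi}
\chi(\ell+\ell')=\chi(\ell)+\chi(\ell')-(\ell,\ell'),\qquad \chi(\ell+E_i)-\chi(\ell)=1-(\ell,E_i).
\end{equation}

The Lipman cone is $\cS'=\sum_i\Z_{\geq0}E_i^*$, and $\cS'_h=\cS'\cap L'_h$. The set $\cS'_h$ has a smallest element $s^h$. Above any $a\in L'_h$ it has a smallest element $\hat a$. All coefficients of every $E_i^*$ are positive. Therefore $s_i>0$ for all $i$, and a bound on one coefficient leaves only finitely many elements of $\cS'$. The critical values mentioned in the introduction form the discrete set $d(\cS')$.

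\subsection{The lattice complex}

\pp\label{pp:lab} A {\it labelled complex} is a graded complex $Y$ over $\F$, finite dimensional in each degree, with a chain map $U$ of degree $-2$ and a homogeneous basis labelled by $L'_h$. We require that $\partial$ and $U$ send a basis element with label $\ell$ to a sum of basis elements with labels $\leq\ell$.

Every order-convex $P\subset L'_h$ defines a subquotient $Y_P$. Suppose that $P'\subset P$ is also order-convex, and that $Y_{\{\ell\}}$ has no homology in degrees $\leq D+1$ for all $\ell\in P\setminus P'$. Then $H(Y_P)\simeq H(Y_{P'})$ in degrees $\leq D$, compatibly with $U$. Indeed, $Y_{P'}$ is obtained from $Y_P$ by removing a quotient and a subcomplex built from these pieces.

A {\it box} is a set $B=\{\ell\in L'_h: a_i\leq\ell_i<b_i\text{ for all }i\}$, where $a,b\in L'_h$ and $a_i<b_i$.

\pp Let $w(\ell)=\chi(\ell)+\sum_ig_i(\ell_i)$ be a function on $L'_h$ with integer valued $g_i$ and finite sublevel sets. The cube $(\ell,I)$ has the vertices $\ell+E_J$, $J\subset I$. Its weight $w(\ell,I)$ is the maximum of $w$ on them, and $S_n(w)$ is the union of the cubes of weight $\leq n$. The cellular cochains
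$$\bL(w):=\textstyle\bigoplus_nC^*(S_n(w);\F)$$
form a labelled complex: the dual of $(\ell,I)\subset S_n(w)$ has label $\ell$ and degree $2n-|I|$.

We write $\bL=\bL(\chi)$ and $\bH(h)=H(\bL)$. Then $\bH^{<t}(s,h)=H(\bL_{\{d<t\}})$, and $\bL_{\geq a}$ consists of the cochains of the spaces $S_n\cap(a+\R_{\geq0}^{\cV})$. The next lemma is standard, cf. \cite[\S7.2]{N23}.

\begin{lemma}\label{lem:loc}
The homology of $\bL(w)_{\{\ell\}}$ is finite dimensional. It vanishes if $w(\ell+E_i)\leq w(\ell)$ for some $i$. Otherwise it is non-zero in degree $2w(\ell)$. In particular, $\bL_{\{\ell\}}$ is acyclic for $\ell\notin\cS'$.
\end{lemma}
\begin{proof}
For $n\geq w(\ell,\cV)$ all the cubes $(\ell,I)$ are present, and they form an acyclic complex. For $i\notin J$ we have
$$w(\ell+E_J+E_i)-w(\ell+E_J)=w(\ell+E_i)-w(\ell)-(E_J,E_i).$$
So $w(\ell+E_i)\leq w(\ell)$ implies $w(\ell,J\cup\{i\})=w(\ell,J)$ for all $J$, and the cubes cancel in pairs. If there is no such $i$, then only the vertex $\ell$ is present for $n=w(\ell)$.
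\end{proof}

\pp\label{pp:red} We will use the Reduction Theorem of L\'aszl\'o and N\'emethi \cite{LN}. Suppose that a graph becomes rational when the Euler numbers on a subset $\overline\cV$ of its vertices are made sufficiently negative. Then its lattice cohomology in the class $h$ is that of the quadrant in the $\overline\cV$--coordinates with corner at the projection of $s^h$. The weight of a point is the value of $\chi$ on the smallest cycle of $L'_h$ over it which meets every $E_v$, $v\notin\overline\cV$, non-positively.

\subsection{Embedded contact homology}\label{ss:ech}

\pp We follow \cite{H14}. Let $\lambda$ be a contact form whose orbits of action $\leq\Lambda$ are nondegenerate. An orbit set is a product $\alpha=\prod\gamma^{m_\gamma}$ of simple Reeb orbits, and $\cA(\alpha)$ is its action. It is a generator if its hyperbolic orbits have multiplicity one. As $M$ is a rational homology sphere, $\alpha$ bounds a unique rational relative class $Z_\alpha$. Its degree is the ECH index
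$$I(\alpha)=c_\tau(Z_\alpha)+Q_\tau(Z_\alpha)+\sum_\gamma\sum_{j=1}^{m_\gamma}\CZ_\tau(\gamma^j)\in\Q .$$
An elliptic orbit with rotation angle $\vartheta$ has $\CZ_\tau(\gamma^j)=2\lfloor j\vartheta\rfloor+1$.

For a generic admissible $J$ on $\R\times M$, let $\cM(\alpha,\beta)$ be the set of holomorphic currents from $\alpha$ to $\beta$. The differential counts $\cM(\alpha,\beta)/\R$ when $I(\alpha)-I(\beta)=1$. The chain map $U$ counts the currents through a generic point when $I(\alpha)-I(\beta)=2$. The generators of class $h$ and action $<t\leq\Lambda$ span a complex with homology $\ECH^{<t}(\lambda,h)$.

Suppose that two forms have the same kernel and that their ratio lies in $(\rho^{-1},\rho)$. Then their filtered ECH groups are {\it $\rho$--interleaved}: there are natural maps from level $t$ of either one to level $\rho t$ of the other, whose composites are induced by inclusion. These maps preserve $h$, $U$ and $I$. They are compatible with the maps to $\ECH(M,\xi,h)$, which is the direct limit over $t$ for any nondegenerate form. See \cite[Theorems 1.3 and 1.9]{HT13}, \cite{H11}, and \cite{CG} for the grading.

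\begin{theorem}[\cite{T,KLT,Z}, see also \cite{BLZ}]\label{th:bb}
Identify $H_1(M,\Z)$ with $L'/L$ by sending the oriented meridian $f_i$ of $E_i$ to $[E_i^*]$. Let $\xi$ be a positive contact structure on $M$ which induces the canonical spin$^c$ structure. Then $\ECH(M,\xi,h)\simeq\bH(h)$ as $\F[U]$--modules, up to an overall shift of the grading.
\end{theorem}

Both sides are $HF^+(-M,\mathfrak s_\xi+{\rm PD}(h))$. This spin$^c$ structure extends over the resolution with Chern classes $Z_K-2\ell$, $\ell\in L'_h$, and lattice cohomology is invariant under conjugation. We will not need any naturality of this isomorphism.

\section{The contact forms associated with the Lipman cone}

\subsection{The form $\lambda_s$ and its models}\label{ss:model}

\pp Until \ref{ss:def} we assume that all $n_i>0$. The manifold $M$ is a union of circle bundles $M_i\to\Sigma_i$ over planar surfaces, glued along tori $T_{ij}$. Near $T_{ij}$ we use angles $\varphi_i,\varphi_j\in\R/\Z$ dual to the fibers $f_i,f_j$.

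On $M_i$ let $\lambda_s$ be $s_i$ times a connection form, such that $d\lambda_s$ is the pullback of an area form of total area $n_i$. Near $T_{ij}$ we require that
$$\lambda_s=x_i\,d\varphi_i+x_j\,d\varphi_j,$$
where $(x_i,x_j)$ runs through the corner of the quadrant $(s_i,s_j)+\R_{\geq0}^2$ along its boundary. By Stokes' theorem these conditions are compatible, because $n_i=-e_is_i-\sum_{j\sim i}s_j$. We use the polar angle of $(x_i,x_j)$ as the coordinate transverse to $T_{ij}$. Then $\lambda_s$ is a continuous positive multiple of a smooth contact form.

This is the construction of Gay and Stipsicz \cite{GS}. The form $\lambda_s$ is the limit of the forms on the boundaries of their shrinking convex neighbourhoods $W$ of a symplectic configuration $\cup E_i$ with areas $n_i$. In particular $W$ is a strong filling of $\xi=\ker\lambda_s$, and $c_1(W)=Z_K$. By \cite{PS}, $\xi$ is the canonical contact structure of the link.

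\pp On each $\Sigma_i$ choose at least one {\it marked disc}. The marked discs are closed and disjoint, and over each of them we write $\lambda_s=s_i\,d\varphi_f+y\,d\varphi_\mu$, where $(y,\varphi_\mu)$ are action--angle coordinates on the disc. The fiber $K$ over the center is a {\it marked fiber}. It has a solid torus neighbourhood $V_K$ over the disc, with longitude $f=f_i$ and meridian $\mu$.

Choose a Morse function $F_i$ on $\Sigma_i$ which equals $y/s_i$ on the marked discs and $x_j/s_i$ near $T_{ij}$. Fix an action bound $\Lambda$ and a small irrational $\ep>0$, and replace $\lambda_s$ on $M_i$ by $\lambda_s/(1+\ep F_i)$. Near $T_{ij}$ the two sides of the quadrant become the lines $x_i+\ep x_j=s_i$ and $\ep x_i+x_j=s_j$. Join them by a strictly convex arc within distance $\ep$ of their intersection. Finally, make the usual small Morse--Bott perturbation along the tori of closed orbits of action $\leq\Lambda$.

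We call the resulting form $\lambda$ a {\it model}. Its kernel is $\xi$, and $\lambda/\lambda_s\to1$ uniformly as $\ep\to0$. For small $\ep$ its simple orbits of action $\leq\Lambda$ are among the following.

$\bullet$ The fibers over the critical points of $F_i$. We label them by $E_i^*$.

$\bullet$ Two orbits near $T_{ij}$ in each primitive class $pf_i+qf_j$ with $p,q>0$. We label them by $pE_i^*+qE_j^*$.

In the fiber framing, respectively the torus framing, all iterates of action $\leq\Lambda$ have $|\CZ|\leq1$. Extending the labels additively we get $\ell(\alpha)\in\cS'$. Its class is the homology class of $\alpha$, and
\begin{equation}\label{eq:act}
\cA(\alpha)/d(\ell(\alpha))\to1\quad\text{as }\ep\to0 .
\end{equation}

\pp After renaming $y$, on $V_K$ we have
\begin{equation}\label{eq:V}
\lambda=x\,d\varphi_f+y\,d\varphi_\mu,\qquad x=s_i-\ep y,\qquad 0\leq y\leq y_0 .
\end{equation}
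The Reeb field is $(\partial_{\varphi_f}+\ep\partial_{\varphi_\mu})/s_i$. So $K$ is the only simple orbit in $V_K$, and its rotation angle is $\ep$.

Over $V_K$ we choose $J\partial_y=\eta(y)(x\partial_{\varphi_\mu}-y\partial_{\varphi_f})$, where $\eta>0$ and $\eta=1/(4\pi xy)$ near $y=0$. If $u$ is the coordinate of $\R$, then
$$z_1=\exp2\pi\Big(\frac u{s_i}-\int y\eta\,dy+\sqrt{-1}\varphi_f\Big),\qquad
z_2=\exp2\pi\Big(\frac{\ep u}{s_i}+\int x\eta\,dy+\sqrt{-1}\varphi_\mu\Big)$$
are holomorphic. They extend to smooth coordinates across $\R\times K$. For suitable constants of integration they give an identification
\begin{equation}\label{eq:z}
\R\times V_K=\{(z_1,z_2)\in\C^*\times\C\ :\ |z_2|\leq|z_1|^\ep\}.
\end{equation}

A curve which stays over $V_K$ has zero $d\lambda$--area, so it covers $\R\times K$. Hence the genericity needed for ECH \cite{HT09} can be achieved by perturbing $J$ outside these solid tori. The point defining $U$ is chosen outside them too.

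Let $\bE=\bE(h)$ be the ECH complex of the model in the class $h$, below action $\Lambda$. We say that a statement holds for {\it fine models} if it holds once the following choices are made in this order: enough marked discs on each $\Sigma_i$, a large $\Lambda$, a small $\ep$ and Morse--Bott perturbation, and a generic $J$. Finitely many such statements can be imposed simultaneously.

\subsection{The index and the Riemann--Roch function}

\begin{lemma}\label{lem:index}
For an orbit set of a model one has $I(\alpha)=2\chi(\ell(\alpha))+\iota(\alpha)$, where
$$\iota(\alpha)=\sum_{\text{\rm fibers }\gamma}\ \sum_{j=1}^{m_\gamma}\big(1+\CZ(\gamma^j)\big)+\sum_{\text{\rm edges }ij}\iota_{ij}(\alpha),$$
and $\iota_{ij}$ depends only on the part of $\alpha$ near $T_{ij}$. Moreover $\iota(\alpha)\geq0$, and $\iota(\alpha)$ has an upper bound depending only on $\ell(\alpha)$.
\end{lemma}
\begin{proof}
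In $W$ every fiber bounds a normal disc of $E_i$, and the orbits near $T_{ij}$ bound chains in the toric chart at $E_i\cap E_j$. Let $Z$ be the resulting chain with boundary $\alpha$, and put $\ell=\ell(\alpha)$. Then $Z\cdot E_i=-(\ell,E_i)$. So $Z+\ell$ is orthogonal to $H_2(W)$, and it is therefore the class $Z_\alpha$ pushed into $W$. It follows that
$$c_\tau(Z_\alpha)+Q_\tau(Z_\alpha)-c_\tau(Z)-Q_\tau(Z)=(Z_K,\ell)+2Z\cdot\ell+(\ell,\ell)=2\chi(\ell).$$
The parts of $Z$ belonging to different fibers or different edges are disjoint. A normal disc has $c_\tau=1$ and $Q_\tau=0$. In a toric chart an orbit of class $(p,q)$ has $c_\tau=p+q$. The pairing $Q_\tau$ of two orbits of classes $(p,q)$ and $(p',q')$ is a linking number of torus knots, so it is $pq'$ or $p'q$. Since $|\CZ|\leq1$, all the claims follow.
\end{proof}

\begin{lemma}\label{lem:stab}
Fix $D$. For fine models, $H_j(\bE)\to\ECH_j(M,\xi,h)$ is an isomorphism for all $j\leq D$.
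\end{lemma}
\begin{proof}
By Lemma \ref{lem:index} and (\ref{eq:act}), the generators of $\bE$ of degree $\leq D+1$ have action below a constant $A$ independent of $\Lambda$. So $\ECH_j^{<t}(\lambda,h)=H_j(\bE)$ for $A\leq t\leq\Lambda$.

Fix a nondegenerate $\lambda_0$ with $1/2<\lambda/\lambda_0<2$ for all small $\ep$, and write $P^t=\ECH_j^{<t}(\lambda_0,h)$. For $8A\leq t\leq\Lambda/2$ the interleaving gives maps
$$H_j(\bE)\to P^{2A}\to H_j(\bE)\to P^t\to H_j(\bE),$$
in which the composites from $H_j(\bE)$ to itself are the identity. Thus $H_j(\bE)=P^{2A}/\ker(P^{2A}\to P^t)$. As $\Lambda$ is arbitrary, this kernel is the same for all $t\geq8A$. Hence $H_j(\bE)$ maps isomorphically onto the image of $P^{2A}$ in $\ECH_j$. The last arrow, for large $\Lambda$, shows that this image contains the image of every $P^t$.
\end{proof}

\subsection{The labels define a filtration}\label{ss:punct}
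Let $\cC$ be a holomorphic current from $\alpha$ to $\beta$ which does not contain $\R\times K$, where $K\subset M_i$ is marked. We repeat its components according to their multiplicities. By its {\it punctures at $K$} we mean its ends at $K$, together with the points of its domain which map to $\R\times K$.

Near an end $|z_1|$ tends to $0$ or $\infty$, and $|z_2|\leq|z_1|^\ep$. So $z_1$ and $z_2$ are meromorphic there. It follows that the number of punctures is finite. Each of them has a {\it type} $(p,q)\in\Z^2$, formed by the orders of $z_1$ and $z_2$. Since $|z_2||z_1|^{-\ep}\to0$ at a puncture,
\begin{equation}\label{eq:type}
q>\ep p .
\end{equation}
The puncture is a positive end of multiplicity $-p$ if $p<0$, a negative end of multiplicity $p$ if $p>0$, and an interior point if $p=0$. Conversely, every meromorphic germ satisfying (\ref{eq:type}) is of one of these three kinds. We claim that
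\begin{equation}\label{eq:flux}
\ell_i(\alpha)-\ell_i(\beta)=\textstyle\sum q ,
\end{equation}
where the sum is over the punctures at $K$.

Let $f_i$ be a fiber very close to $K$. The proof of Lemma \ref{lem:index} gives $\lk(\alpha,f_i)=\ell_i(\alpha)$. So the left side of (\ref{eq:flux}) is the intersection number of $\cC$ with $\R\times f_i$. This cylinder is the level set of $z_2|z_1|^{-\ep}$ at a small non-zero value. On $\cC$ this function is small only near the punctures, and at a puncture it has winding number $q$. This proves the claim.

Below action $\Lambda$ the integers $p$ are bounded. So for small $\ep$ the inequality (\ref{eq:type}) forces $q\geq0$. Hence $\cM(\alpha,\beta)\neq\emptyset$ implies $\ell(\alpha)\geq\ell(\beta)$, that is, {\it $\bE$ is a labelled complex}.

\subsection{The modules $\ECH^{<t}(s,h)$}\label{ss:def}
Let $t\notin d(\cS')$. By (\ref{eq:act}), for fine models
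\begin{equation}\label{eq:def}
\ECH^{<t}(s,h):=\ECH^{<t}(\lambda,h)=H(\bE_{\{d<t\}}).
\end{equation}
Fine models have no orbit sets with action near $t$, and their ratios are close to $1$. By interleaving, on any bounded range of levels (\ref{eq:def}) is therefore a well defined persistence module of graded $\F[U]$--modules.

Now let $s$ move in the open cone $\{n_i>0\}$, and round the corners of $\lambda_s$ by translates of a fixed arc. The conformal factor of the Gray isotopy has logarithmic derivative $\dot\lambda(R)$, where $R$ is the Reeb field. On $M_i$ this is $\dot s_i/s_i$. Along a rounded corner it is $(p\dot s_i+q\dot s_j)/(px_i+qx_j)$, with real $p,q\geq0$ and $(x_i,x_j)\geq(s_i,s_j)$. Hence $|\dot\lambda(R)|\leq\max_i|\dot s_i|/s_i$.

The $s_i$ stay positive on the boundary of the cone. So if some $n_i$ vanish, the same interleaving argument applies to the fine models of all interior points $s'$ close to $s$. We define $\ECH^{<t}(s,h)$ by these models. Formula (\ref{eq:def}) remains valid, with $d=-(s,\cdot)$.

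\section{The main construction}

\subsection{The Box Theorem and the refilled manifold}

\begin{theorem}[Box Theorem]\label{th:box}
Let $B\subset L'_h$ be a box. For fine models there is a degree preserving isomorphism of $\F[U]$--modules $H(\bE_B)\simeq H(\bL_B)$.
\end{theorem}

The proof occupies this section. Let $a$ and $b$ be the corners of $B$. The construction depends on positive integers $k_i$ and on a large integer $N>\max_i(b_i-a_i)$, which will be chosen in \ref{ss:proof}.

\pp In $M_i$ select $2k_i$ marked fibers. Give $k_i$ of them the sign $\sigma=+1$, and the others the sign $\sigma=-1$. In this section $K$ runs over the selected fibers, and $i$ and $\sigma$ denote its vertex and its sign.

Let $M'$ be obtained by refilling each $V_K$ along the slope
$$\mu'=N\mu+\sigma f .$$
To define a contact form $\lambda'$ on it, we keep the formula (\ref{eq:V}), but we let $y$ start at the solution of $Ny+\sigma x=0$, and we collapse $\mu'$ there. This solution is smaller than $y_0$ when $N$ is large. We denote the new solid torus by $V'_K$ and its core by $K'$. The manifold $M'$ is plumbed along a graph $\Gamma'$ which has one new leg for each $K$:
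$$\begin{array}{l|c|c}
&\sigma=-1&\sigma=+1\\ \hline
\text{Euler numbers on the leg}&-N&-2,\dots,-2\quad(N-1\text{ times})\\
\text{change of }e_i&0&-1\\
\text{fibers along the leg}&\mu&f+\mu,\ \dots,\ f+(N-1)\mu\\
\text{rotation angle of }K'&-1/(N+\ep)&-1+1/(N-\ep)
\end{array}$$
The rotation angle refers to the framing by the last fiber $f'$ of the leg. It is found by writing $f+\ep\mu$ in the oriented basis $(f',\mu')$. In both columns
\begin{equation}\label{eq:p'}
pf+q\mu=p'f'+q'\mu',\qquad\text{where }\ p'=Np-\sigma q .
\end{equation}
Eliminating a leg from the intersection form changes $e_i$ by $-\sigma/N$ in total. These changes cancel, so $\Gamma'$ is negative definite. As before, $\xi'=\ker\lambda'$ is independent of $\ep$, and $\lambda'$ converges uniformly as $\ep\to0$.

\pp\label{pp:htpy} The form $\lambda'$ is not a model for $\Gamma'$, since its Reeb field does not turn along the legs. However, the closed form $N\,d\varphi_f-\sigma\,d\varphi_\mu$ extends over $V'_K$. It is positive on this Reeb field, on $f$, and on all the fibers of the leg. So linear interpolation deforms the Reeb field, through nowhere zero fields tangent to $K'$, into one which turns as in a model for $\Gamma'$.

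Such a homotopy changes neither the spin$^c$ structure nor $c_\tau+Q_\tau$. Hence Theorem \ref{th:bb} applies to $\xi'$. Likewise the index formula of Lemma \ref{lem:index} holds for $\lambda'$, with $K'$ counted as a fiber of the last vertex of its leg, and with the rotation angles above.

\subsection{The weights and the generators after refilling}

\pp For $\ell\in L'_h$ define integers
$$r_K(\ell)=\begin{cases}\ell_i-a_i&(\sigma=+1),\\ b_i-1-\ell_i&(\sigma=-1),\end{cases}
\qquad r_K=N\nu_K+\bar r_K,\quad 0\leq\bar r_K<N .$$
Let $g_K$ be the function of $\ell_i$ with $g_K(a)=0$ and $g_K(\ell+E_i)-g_K(\ell)=\nu_K(\ell)$. Put
$$\psi=\chi+\textstyle\sum_Kg_K,\qquad \bar\ell=\ell+\sum_K\nu_K(\ell)E_i^* .$$
All $\nu_K$ vanish on $B$, so $\psi=\chi$ on $\{a\leq\ell\leq b\}$. For two fibers of $M_i$ with opposite signs the sum of the $r_K$ lies in $[0,N)$, so the sum of the $\nu_K$ is $0$ or $-1$. Together with (\ref{eq:chi}) this gives
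\begin{equation}\label{eq:psi}
\psi(\ell+E_i)-\psi(\ell)=1-(\bar\ell,E_i),\qquad \psi(\ell)\geq\chi(\ell)-\textstyle\sum_ik_i|\ell_i-a_i| .
\end{equation}

\pp Let $a'$ be the dual cycle of $\Gamma'$ with $(a',E_i)=(a,E_i)$ for $i\in\cV$, whose intersection number is $-r_K(a)$ with the last curve of the leg of $K$, and zero with the other new curves. Let $h'$ be its class. The cycles of class $h'$ are $\ell'=a'+(l,x)$, where $l\in L$ and $x$ is an integral vector on the legs. We say that $\ell'$ lies over $\ell=a+l$.

On a leg with $\sigma=-1$ there is one coordinate $x$. On a leg with $\sigma=+1$ there are coordinates $x_1,\dots,x_{N-1}$. In this case we put $x_0=l_i$, $x_N=0$ and $\delta_j=x_{j-1}-x_j$, so that $\delta_1+\dots+\delta_N=r_K(\ell)$. Then
\begin{equation}\label{eq:int}
-(\ell',E_v)=\begin{cases}
Nx+r_K(\ell)&\text{on a leg with }\sigma=-1,\\
\delta_{j+1}-\delta_j&\text{at the $j$-th vertex of a leg with }\sigma=+1,\\
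-(\ell,E_i)+\sum\delta_1-\sum x&\text{at }v=i\in\cV,
\end{cases}
\end{equation}
where the two sums are over the legs at $i$ with $\sigma=+1$ and $\sigma=-1$ respectively.

For any tree, $\chi(\sum y_vE_v)=\sum_v\big(y_v-e_v\binom{y_v}2\big)-\sum_{\text{edges }vv'}y_vy_{v'}$. This and (\ref{eq:chi}) give the Riemann--Roch function of $\Gamma'$:
\begin{equation}\label{eq:G}
\chi'(\ell')={\rm const}+\chi(\ell)+\sum_KG_K,\qquad
G_K=\begin{cases}N\binom x2+(r_K(\ell)+1)x&(\sigma=-1),\\[1mm] \sum_{j=1}^N\binom{\delta_j}2&(\sigma=+1).\end{cases}
\end{equation}

\begin{lemma}\label{lem:psi}
For fixed $\ell$ the minimum of $G_K$ is $g_K(\ell)$. Moreover $\ECH(M',\xi',h')\simeq H(\bL(\psi))$ as $\F[U]$--modules, up to a shift of the grading.
\end{lemma}
\begin{proof}
For $\sigma=-1$, increasing $x$ by one changes $G_K$ by $Nx+r_K+1$. So $x=-\nu_K(\ell)$ is a minimum point both over $\ell$ and over $\ell+E_i$, and the two minima differ by $\nu_K(\ell)$. For $\sigma=+1$ the minimum is attained when all $\delta_j\in\{\nu_K,\nu_K+1\}$. Passing to $\ell+E_i$ changes one $\delta_j$ from $\nu_K$ to $\nu_K+1$, which adds $\nu_K$. Both minima vanish at $\ell=a$. This proves the first claim.

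We apply \ref{pp:red} to $\Gamma'$ with $\overline\cV=\cV$. This is allowed, since a tree with $-e_v$ at least the valency at every vertex is rational. By (\ref{eq:int}), the smallest cycle $\ell'$ over $\ell$ which meets the legs non-positively has $x=-\nu_K$, respectively a non-decreasing sequence $\delta_j\in\{\nu_K,\nu_K+1\}$. So the reduced weight is $\psi+{\rm const}$, on a quadrant of $L'_h$.

The same formula gives $(\ell',E_i)=(\bar\ell,E_i)$ for $i\in\cV$. If $\bar\ell\in\cS'$, then $\ell'$ is in the Lipman cone of $\Gamma'$, so $\ell$ is in that quadrant. All other labels are acyclic, by (\ref{eq:psi}) and Lemma \ref{lem:loc}. Hence the quadrant can be replaced by $L'_h$. Now use Theorem \ref{th:bb}.
\end{proof}

\pp A {\it virtual orbit set} of $M$ is a product $\alpha=\alpha^\circ\prod_KK^{m_K}$, where $m_K\in\Z$ and the orbit set $\alpha^\circ$ contains no selected fiber. If its label $\ell=\ell(\alpha)$ lies in $L'_h$, we put
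$$m'_K=Nm_K+r_K(\ell),\qquad \bar m_K=m_K+\nu_K(\ell),$$
$$\alpha'=\alpha^\circ\textstyle\prod_K(K')^{m'_K},\qquad\bar\alpha=\alpha^\circ\prod_KK^{\bar m_K}.$$
Then $m'_K=N\bar m_K+\bar r_K(\ell)$ and $\ell(\bar\alpha)=\bar\ell$. In particular $m'_K\geq0$ if and only if $\bar m_K\geq0$.

\begin{lemma}\label{lem:gen}
The map $\alpha\mapsto\alpha'$ is a bijection from the virtual orbit sets of class $h$ with all $\bar m_K\geq0$ onto the orbit sets of $\lambda'$ of class $h'$. Below action $\Lambda$ and for small $\ep$, up to a constant which is independent of $\Lambda$ and $\ep$,
\begin{equation}\label{eq:I'}
I(\alpha')=2\psi(\ell(\alpha))+\iota(\bar\alpha).
\end{equation}
\end{lemma}
\begin{proof}
Let $\alpha^\circ\prod(K')^{m'_K}$ be an orbit set of class $h'$, and let its label $\ell'$ for the graph $\Gamma'$ lie over $\ell$. For $\sigma=-1$ put $m_K=x$. For $\sigma=+1$ the cycle $\ell'$ meets only the last curve of the leg. So (\ref{eq:int}) gives $\delta_1=\dots=\delta_{N-1}=:-m_K$ and $\delta_N=m'_K-m_K$. In both cases $m'_K=Nm_K+r_K(\ell)$. The last line of (\ref{eq:int}) says that $\ell=\ell(\alpha^\circ)+\sum m_KE_i^*$. These steps are reversible, which proves the first claim.

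For the index we use \ref{pp:htpy} and (\ref{eq:G}). The orbit $K$ contributes $2\bar m_K$ to $\iota(\bar\alpha)$. So, dropping the index $K$ and writing $\vartheta$ for the rotation angle of $K'$, we have to check that
$$(G-g)+\textstyle\sum_{j=1}^{m'}(\lfloor j\vartheta\rfloor+1)=\bar m .$$
For $\sigma=-1$ and small $\ep$ we have $\lfloor j\vartheta\rfloor+1=-\lfloor(j-1)/N\rfloor$. The two terms are
$$N\tbinom{\bar m}2+(\bar r+1)\bar m\qquad\text{and}\qquad-N\tbinom{\bar m}2-\bar r\bar m .$$
For $\sigma=+1$ we have $\lfloor j\vartheta\rfloor+1=1-j+\lfloor j/N\rfloor$, and $G-g=\sum_j\binom{\delta_j-\nu}2$. The two terms are
$$(N-1)\tbinom{\bar m+1}2+\tbinom{m'-\bar m}2\qquad\text{and}\qquad-\tbinom{m'}2+N\tbinom{\bar m}2+(\bar r+1)\bar m .$$
Their sum is $N\bar m^2-m'\bar m+(\bar r+1)\bar m=\bar m$.
\end{proof}

Let $\bE'$ be the ECH complex of $\lambda'$ in the class $h'$ below action $\Lambda$, graded by the right side of (\ref{eq:I'}). By (\ref{eq:psi}), a bound on the degree bounds $\ell$ and $\bar\ell$, hence the action. So the proof of Lemma \ref{lem:stab} applies to $\bE'$ as well.

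\subsection{The holomorphic curves after refilling}
In the basis $(f',\mu')$ the form $\lambda'|V'_K$ again has the shape (\ref{eq:V}). Choose $J'$ over $V'_K$ by the recipe of \ref{ss:model}, so that it agrees with $J$ near the boundary. Elsewhere put $J'=J$. We may take $J$ generic for both manifolds.

The functions $z_1,z_2$ continue from the boundary to $\R\times(V'_K\setminus K')$. By (\ref{eq:z}), applied in the new basis, they identify this set with $\{0<|z_2|\leq|z_1|^\ep\}$. The coordinates (\ref{eq:z}) of $V'_K$ are constant multiples of the monomials in $z_1,z_2$ dual to $(f',\mu')$. We obtain an $\R$--equivariant biholomorphism
\begin{equation}\label{eq:bir}
\R\times(M\setminus\cup K)\ \simeq\ \R\times(M'\setminus\cup K'),
\end{equation}
which is the identity outside the solid tori.

A puncture of type $(p,q)$ becomes one of type $(p',q')$, as in (\ref{eq:p'}). Condition (\ref{eq:type}) says that the puncture approaches the core, so it is preserved. By \ref{ss:punct}, the map (\ref{eq:bir}) gives a bijection $\cC\leftrightarrow\cC'$ between the holomorphic currents which contain no cylinder over a core. Under this bijection interior points may turn into ends, and conversely.

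\begin{proposition}\label{prop:curves}
Let $\ep$ be small, and let $\alpha',\beta'$ be orbit sets of class $h'$ and action less than $\Lambda$.

(a) If $\cM(\alpha',\beta')\neq\emptyset$, then $\ell(\alpha)\geq\ell(\beta)$.

(b) If $\nu_K(\ell(\alpha))=\nu_K(\ell(\beta))$ for all $K$, then there is an $\R$--equivariant bijection $\cM(\alpha',\beta')\simeq\cM(\bar\alpha,\bar\beta)$ which leaves the currents unchanged outside the solid tori.
\end{proposition}
\begin{proof}
Take a current in one of these two sets, and remove its cylinders over the cores. We get a pair $\cC\leftrightarrow\cC'$. Either the integers $p$ or the integers $p'$ of its punctures are bounded independently of $\ep$. The inequality $q>\ep p$ is equivalent to $(N-\sigma\ep)q>\ep p'$. So in both cases $q\geq0$ at every puncture.

Write $\partial\cC$ for the formal difference of the positive and the negative asymptotics. Its multiplicity at $K$ is $-\sum p$. By (\ref{eq:flux}), its label has $E_i$--coefficient $\sum q$. The multiplicity of $\partial\cC'$ at $K'$ is
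$$-\textstyle\sum p'=N(-\sum p)+\sigma\sum q .$$
Thus $\partial\cC\mapsto\partial\cC'$ is the linear part of the affine map $\alpha\mapsto\alpha'$, and this map is injective by the proof of Lemma \ref{lem:gen}. Therefore $\partial\cC=\alpha-\beta$ if and only if $\partial\cC'=\alpha'-\beta'$. Since all $q\geq0$, this proves (a).

In (b) we have $\alpha-\beta=\bar\alpha-\bar\beta$. It remains to see when the cylinders over the cores can be added back. The current $\cC$ extends to an element of $\cM(\bar\alpha,\bar\beta)$, necessarily a unique one, exactly when its positive ends at each $K$ have total multiplicity at most $\bar m_K=\bar m_K(\alpha)$. Equivalently,
$$\bar m_K+\textstyle\sum_Sp\geq0$$
for every set $S$ of punctures at $K$. Similarly, $\cC'$ extends exactly when all the numbers
$$m'_K+\textstyle\sum_Sp'=N\big(\bar m_K+\sum_Sp\big)+\big(\bar r_K(\ell(\alpha))-\sigma\sum_Sq\big)$$
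are non-negative. We have $0\leq\sum_Sq\leq\ell_i(\alpha)-\ell_i(\beta)$, and the two values of $\nu_K$ agree. So the last bracket lies between $\bar r_K(\ell(\alpha))$ and $\bar r_K(\ell(\beta))$, hence in $[0,N)$. The two conditions are therefore equivalent.
\end{proof}

\subsection{Proof of the Box Theorem}\label{ss:proof}

\pp {\bf The choices.} By Theorem \ref{th:bb} there is an integer $c$ with $\ECH_{*+c}(M,\xi,0)\simeq\bH_*(0)$. By Lemmas \ref{lem:loc} and \ref{lem:index} there is a $D_0$, independent of the model, such that $\bE_B$ and $H(\bL_B)$ vanish outside the degrees $[-D_0,D_0]$. Put $D=D_0+2|c|+3$.

Choose the $k_i$ so that $\Theta:=\sum k_iE_i^*$ lies in $L'_h$, and put $\Delta=2\chi(b-\Theta)-2\chi(b)$. The number $\Delta$ grows quadratically with $\Theta$, and $S_n$ is contractible for $n\gg0$. So we can take the $k_i$ so large that the following hold.

(i) $k_iE_i^*\geq b$ for every $i$.

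(ii) Both $\ECH(M,\xi,0)$ and $\bH(0)$ are non-zero in some degree below $\Delta-D$. In both, $U$ maps degree $j+2$ bijectively onto degree $j$ for all $j\geq\Delta-D$.

Now fix the marked discs. The set
$$\Omega=\{\ell\in L'_h\ :\ 2\chi(\ell)-2\textstyle\sum_ik_i|\ell_i-a_i|\leq D+1+|\cV|\}$$
is finite and independent of $N$. By (\ref{eq:psi}), it contains the labels of all the generators of $\bE'$ and of $\bL(\psi)$ of degree $\leq D+1$. Choose $N$ so large that the refilling is defined, and that $|r_K|<N$ at the vertices of all the cubes with label in $\Omega$. Finally choose $\Lambda$, $\ep$ and $J$. We require that the previous lemmas apply, and that Lemma \ref{lem:stab} holds for $\bE'$ up to degree $D$ and for $\bE(0)$ up to degree $D+\Delta$.

\pp {\bf Two exact sequences.} A label $\ell$ can occur in $\bE'$, or be non-acyclic in $\bL(\psi)$, only if $\bar\ell\in\cS'$. For $\ell\in\Omega$ our choice of $N$ gives
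$$\bar\ell=\ell-\sum_{i\,:\,\ell_i\notin[a_i,b_i)}k_iE_i^* .$$
Suppose that $\bar\ell\in\cS'$ and $\ell\notin B$. Then $\ell\geq k_iE_i^*$ for some $i$. By (i) we get $\ell\geq b$, so {\it every} $i$ occurs in the sum. Hence the relevant labels in $\Omega$ are of just two kinds:
$$\begin{array}{llll}
\text{near:}&\ell\in B,&\bar\ell=\ell,&2\psi(\ell)=2\chi(\ell);\\[1mm]
\text{far:}&\ell\geq\Theta,&\bar\ell=\ell-\Theta,&2\psi(\ell)=2\chi(\ell)+2(\Theta,\ell-b)=2\chi(\ell-\Theta)-\Delta .
\end{array}$$
On each kind the $\nu_K$ are constant.

In degrees $\leq D+1$ the map $\alpha'\mapsto\bar\alpha$ identifies the near generators of $\bE'$ with the generators of $\bE_B$. It identifies the far generators of degree $j$ with the generators of $\bE(0)$ of degree $j+\Delta$. It reaches all of the latter, since their labels translated by $\Theta$ lie in $\Omega$. By Proposition \ref{prop:curves}(a) the near generators span a subcomplex. By part (b) both identifications respect $\partial$ and $U$. So in degrees $j\leq D$ we get a long exact sequence, compatible with $U$,
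\begin{equation}\label{eq:les1}
\cdots\to H_j(\bE_B)\to\ECH_j(M',\xi',h')\to\ECH_{j+\Delta}(M,\xi,0)\to H_{j-1}(\bE_B)\to\cdots .
\end{equation}

On the lattice side consider the quotient $\bL(\psi)\to\bL(\psi)_{\geq\Theta}$. In degrees $\leq D+1$ its target is the complex $\bL_{\geq0}$ of the class $0$, shifted by $\Delta$, and this complex computes $\bH(0)$. By \ref{pp:lab}, in degrees $\leq D$ the kernel has the homology of $\bL(\psi)_B=\bL_B$. So for $j\leq D$ we also have
\begin{equation}\label{eq:les2}
\cdots\to H_j(\bL_B)\to H_j(\bL(\psi))\to\bH_{j+\Delta}(0)\to H_{j-1}(\bL_B)\to\cdots .
\end{equation}

\pp {\bf Recognizing the box.} By Lemma \ref{lem:psi} the middle terms of the two sequences are isomorphic up to a shift. By (ii) their lowest non-zero degrees are those of the third terms. Hence the shift is $c$.

The connecting maps vanish. Indeed, by (ii), a class of the third term in a degree $j\in[-D_0+1,D_0+1]$ is a $U$--multiple of a class in a degree belonging to $(D_0+1,D_0+3]$. The connecting map kills that class for degree reasons.

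Let $-D\leq D_1\leq-D_0-2$ and $D_0\leq D_2\leq D$. Consider the homogeneous classes $z$ of the middle term such that
$$\deg z\leq D_2,\qquad U^ez=0\ \text{ for some $e$ with }\deg z-2e\geq D_1 .$$
Every class coming from the first term has this property. Conversely, by (ii), such a $z$ maps to zero in the third term. So in both sequences these classes span the first term.

We apply this description to the interval $[-D+|c|,D-|c|]$ in (\ref{eq:les1}), and to its translate by $-c$ in (\ref{eq:les2}). We get an isomorphism of $\F[U]$--modules $H_{*+c}(\bE_B)\simeq H_*(\bL_B)$.

The number $c$ depends neither on $h$ nor on $B$. For $B=\{0\}$ the complex $\bE_B$ is spanned by the empty orbit set, which has degree $0$. Also $H_0(\bL_B)\neq0$, by Lemma \ref{lem:loc}. Hence $c=0$. \qed

\section{The pages of the two spectral sequences}

\subsection{One vertex in the support, and the page $E^1$}
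The complex $\bE$ has no labels outside $\cS'$, and in $\bL$ these labels are acyclic. So, by \ref{pp:lab}, the Box Theorem extends to every order-convex set $P$ for which there is a box $B$ with $P\cap\cS'\subset B\subset P$.

\begin{proof}[Proof of Theorem \ref{th:main}(a)]
Here $d(\ell)=n_v\ell_v$. The sets $\{d<t\}$ and $\{t_1<d<t_2\}$ meet $\cS'$ in finite sets, so they are of the above type. In particular $\ECH^{<t}(s,h)\simeq\bH^{<t}(s,h)$.

Consider the long exact sequences of the pair of levels $t_1<t_2$ for $\bE$ and for $\bL$. Their corresponding terms have equal dimensions, and only finitely many are non-zero. In such a sequence the dimensions determine the ranks of all the maps. So the maps from level $t_1$ to level $t_2$ have equal ranks in each degree, and these ranks determine the barcode.
\end{proof}

For arbitrary $s$, the $E^1$ pages at a critical value $t$ are $H(\bE_{\{d=t\}})$ and $H(\bL_{\{d=t\}})$. Two comparable labels with the same value of $d=\sum n_i\ell_i$ have the same coefficient $\ell_i$ whenever $n_i>0$. Hence both complexes split into direct sums according to these coefficients. Each summand belongs to a set $P$ of the above type. This proves the first claim of Theorem \ref{th:main}(c).

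\subsection{The page $E^\infty$ and the ECH spectrum}
Fix $a\in L'_h$ and $D$. In degrees $\leq D+1$ the complexes $\bE_{\geq a}$ and $\bL_{\geq a}$ coincide with their parts over a large box, which does not depend on the model. So for fine models
\begin{equation}\label{eq:quad}
H(\bE_{\geq a})\simeq H(\bL_{\geq a})\quad\text{in degrees $\leq D$, compatibly with $U$.}
\end{equation}
The case $a=s^h$ shows that the isomorphism of Theorem \ref{th:bb} preserves the degree for every $h$. In particular the classes $\zeta_n$ exist in the range stated in the introduction.

\begin{lemma}\label{lem:tower}
If $\chi(a)\leq n$, then for fine models the image of $\zeta_n$ in $H(\bE_{\geq a})$ is non-zero.
\end{lemma}
\begin{proof}
Only finitely many $\ell\in\cS'$ fail to be $\geq a$. So, by Lemma \ref{lem:index}, the kernel of $\bE\to\bE_{\geq a}$ lives in degrees bounded independently of the model. Hence we can fix $n'\geq n$ such that $H_{2n'}(\bE_{\geq a})$ is spanned by the image of $\zeta_{n'}$.

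In $H(\bL_{\geq a})$ the map $U^{n'-n}$ sends the unit class of $S_{n'}\cap(a+\R_{\geq0}^\cV)$ to the unit class of $S_n\cap(a+\R_{\geq0}^\cV)$. The last space contains $a$, so this map is non-zero in degree $2n'$. By (\ref{eq:quad}) the same is true in $H(\bE_{\geq a})$. Finally, $U^{n'-n}\zeta_{n'}=\zeta_n$.
\end{proof}

\begin{proof}[Proof of (\ref{eq:spec})]
By Lemma \ref{lem:stab} the class $\zeta_n$ is represented in $\bE$. By Lemma \ref{lem:index} every generator of degree $2n$ has $\chi(\ell)\leq n$. This gives the inequality $\leq$.

Conversely, let $\chi(a)\leq n$ and $t<d(a)$. Then $\bE_{\{d<t\}}$ maps to zero in $\bE_{\geq a}$. By Lemma \ref{lem:tower} it contains no representative of $\zeta_n$. So $c_n\geq d(a)$.
\end{proof}

\section{The rational case}

\subsection{Quadrants}
In this section $\Gamma$ is rational. By Artin's criterion \cite{Ar} this means that $\chi(x)\geq1$ for all $x\in L$ with $x>0$. For $a\in\cS'_h$ and such an $x$ we get
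\begin{equation}\label{eq:mono}
\chi(a+x)=\chi(a)+\chi(x)-(a,x)\geq\chi(a)+1 .
\end{equation}
The following variant of N\'emethi's vanishing theorem \cite{N08} is well known, cf. \cite{GN}.

\begin{lemma}\label{lem:acyc}
For $a\in\cS'_h$ the space $S_n\cap(a+\R_{\geq0}^\cV)$ is empty if $n<\chi(a)$. Otherwise it has the homology of a point.
\end{lemma}
\begin{proof}
The first claim follows from (\ref{eq:mono}). For the second, filter the cubes by their largest vertex $y=a+x$. If $x>0$, then $(x-Z_K,x)=-2\chi(x)<0$. So there is an $i$ with $x_i>0$ and $(y-Z_K,E_i)\leq(x-Z_K,E_i)\leq-1$. For $i\notin J$ we get
$$\chi(y-E_J-E_i)-\chi(y-E_J)=(y-E_J-Z_K,E_i)+1\leq0 .$$
Hence the cubes of the quadrant with largest vertex $y$ cancel in pairs of equal weight. Only the point $a$ remains.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}(b)}
We show that the homology of the quadrants determines the labelled complex. This is a formality argument, similar in spirit to the one for plumbed L--space links in \cite{BLZ}.

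Fix a large $n_0$, put $D=2n_0+2$, and let $P=\{\ell\in\cS'_h:\chi(\ell)\leq n_0\}$. Let $A$ be the graded dual either of $\bL$ or of the complex $\bE$ of a fine model. Its differential $\partial$ has degree $1$, the map $U$ has degree $2$, and the $A_{\geq a}$ are subcomplexes.

By Lemma \ref{lem:acyc}, (\ref{eq:quad}) and Lemma \ref{lem:tower}, the following holds in degrees $\leq D$. The module $H(A)$ is free on one generator of degree $2\chi(s^h)$. For $a\in P$ the module $H(A_{\geq a})$ maps isomorphically onto its part of degree $\geq2\chi(a)$. Consequently
\begin{equation}\label{eq:van}
H^j(A/A_{\geq a})=0\qquad\text{for }a\in P,\quad 2\chi(a)\leq j<D .
\end{equation}

Let $\bB$ be the free $\F[U]$--module on the chains $\pi=[\ell^0<\dots<\ell^q]$ of $P$. We give $\pi$ the label $\ell^0$ and the degree $2\chi(\ell^q)-q$. The differential is the simplicial boundary, except that the face omitting $\ell^q$ gets the factor $U^{\chi(\ell^q)-\chi(\ell^{q-1})}$. Then $\bB_{\geq a}$ is the sum over $n$ of the chain complexes of the posets $\{\ell\in P:\ell\geq a,\ \chi(\ell)\leq n\}$. For $a\in P$ each of these posets is empty or has the minimum $a$. So $H(\bB_{\geq a})$ is free on $[a]$.

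Choose a cocycle $z$ which represents the generator of $H(A)$. Define an $\F[U]$--linear chain map $\Phi:\bB\to A$ by $\Phi[\ell]=U^{\chi(\ell)-\chi(s^h)}z$, and by zero on the longer chains. We deform $\Phi$, by induction on $q$, so that $\Phi(\pi)\in A_{\geq\ell^0}$ for all $\pi$.

Suppose that this holds for the shorter chains. Then $\Phi(\pi)$ is a cocycle of $A/A_{\geq\ell^0}$. By (\ref{eq:mono}) its degree satisfies
$$2\chi(\ell^0)\leq2\chi(\ell^q)-q\leq2n_0 .$$
By (\ref{eq:van}) there is a $y_\pi$ with $\Phi(\pi)+\partial y_\pi\in A_{\geq\ell^0}$. Let $Y$ be the $\F[U]$--linear map which sends $\pi$ to $y_\pi$ on the chains of length $q$, and vanishes on the other chains. Replace $\Phi$ by $\Phi+\partial Y+Y\partial$. This leaves the shorter chains untouched and completes the induction.

We claim that for every $a\in L'_h$ the map $\bB_{\geq a}\to A_{\geq a}$ is an isomorphism on cohomology in degrees $\leq2n_0$. We may replace $a$ by $\hat a$. If $\hat a\in P$, then in these degrees both sides are the same submodule of $H(\bB)\simeq H(A)$. If $\hat a\notin P$, then both sides vanish in these degrees, by (\ref{eq:mono}) and Lemmas \ref{lem:index} and \ref{lem:acyc}.

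The piece of the cone of $\Phi$ with label $\ell$ is resolved by the Koszul complex formed by its parts over the quadrants $\{\geq\ell+E_J\}$, $J\subset\cV$. So every such piece is acyclic in degrees $<2n_0-|\cV|-1$. Hence $\Phi$ induces isomorphisms $H(\bB_{\{d<t\}})\to H(A_{\{d<t\}})$ in degrees $<2n_0-|\cV|-2$. They commute with $U$ and with the change of $t$.

The complex $\bB$ is the same for the two choices of $A$. For $t$ in a bounded range, the degrees occurring in $H(\bE_{\{d<t\}})$ and in $H(\bL_{\{d<t\}})$ are bounded independently of the model. Taking $n_0$ large and dualizing, we obtain the theorem. \qed

\section{Decorations and rotation numbers}

\subsection{Proof of Theorem \ref{th:knot}}
We use the notation of \ref{pp:knot}. Let $f=f_{v_0}$, and let $\mu$ be the meridian of $K$. Then $\lk(f,K)=m_C$ and $\lk(\mu,K)=1$.

By toric blow ups over $E_{v_0}\cap\tilde C$ we create a leg at $v_0$. We arrange that $E_{v_1}:=E_{p,q}$ occurs in the new graph, and that $\tilde C$ meets the last curve $E_{v_2}\neq E_{v_1}$ of the leg. Further blow ups do not change the lattice barcode of $s(\theta_0)$, by \cite[\S4.4]{N23}.

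The pieces beyond $v_1$, together with a collar in $M_{v_1}$, form a solid torus $V$ with core $K$. In $V$ the fiber $f_{v_1}=pf+q\mu$ is homologous to $pK$. Since $s(\theta_0)_i=\lk(f_i,f_{v_1})/p$, we get
\begin{equation}\label{eq:coef}
s(\theta_0)_{v_2}=\theta_0,\qquad s(\theta_0)_i=\lk(f_i,K)\quad\text{for $i$ not beyond }v_1 .
\end{equation}

Take an interior $s'$ close to $s(\theta_0)$, and choose $\lambda_{s'}$ torus invariant on $V$. There it equals $x\,d\varphi_f+y\,d\varphi_\mu$, where $(x,y)$ follows a polygonal path ending at $(s'_{v_2},0)$. The first side is orthogonal to $(p,q)$. The affine lengths of the other sides are the areas $n'_j$, which tend to zero as $s'\to s(\theta_0)$. So these sides lie in a small neighbourhood of $(\theta_0,0)$.

Within this neighbourhood we change the path. We continue the first side almost to the axis $y=0$, and we finish with a short segment orthogonal to $(1,\theta-m_C)$. The new path is still transverse to the rays from the origin. After rounding all the corners, in $V$ and outside it, we get a smooth form $\hat\lambda$ with the same kernel, and $\hat\lambda/\lambda_{s'}$ is close to $1$. The knot $K$ is an elliptic orbit of $\hat\lambda$. Its rotation number is $\theta$, and its action is close to $\theta_0$.

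Represent $\lk(\cdot,K)$ by a closed form $\omega$ on $M\setminus K$. We can take it invariant under the circle actions, with constant coefficients near the plumbing tori, and equal to $m_C\,d\varphi_f+d\varphi_\mu$ on $V$. Let $\hat R$ be the Reeb field of $\hat\lambda$. By (\ref{eq:coef}), the function $\omega(\hat R)$ is close to $1$ outside $V$ and along the first side. On the rest of $V$ the field $\hat R$ is close to $(\partial_{\varphi_f}+\varrho\,\partial_{\varphi_\mu})/\theta_0$, where $m_C+\varrho$ is between $\theta_0$ and $\theta$. There $\omega(\hat R)$ is close to $(m_C+\varrho)/\theta_0$.

Fix $\rho'$ with $\max\{\theta/\theta_0,\theta_0/\theta\}<\rho'<\rho$. By the above, we can arrange that $\omega(\hat R)$ and $\theta/\cA(K)$ take their values in a compact subset of $(1/\rho',\rho')$. This remains true after a small perturbation, supported away from $K$, which makes $\hat\lambda$ nondegenerate. Integrating $\omega$ along the orbits, we find that
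$$\cA(\alpha)/\rho'<\cF(\alpha)<\rho'\cA(\alpha)$$
for every non-empty orbit set, with no bound on its action.

So the knot filtration and the action filtration of $\hat\lambda$ are $\rho'$--interleaved. By \ref{ss:def}, the latter is interleaved with $\ECH^{<t}(s(\theta_0),0)$, with a constant as close to $1$ as we wish. It remains to apply Theorem \ref{th:main}(a). \qed

\subsection{Proof of Corollary \ref{cor:alg}}
Now $X$ is smooth, so $\Gamma$ is rational and $L'=L$. Take $s=s(\theta_0)$. Up to labels outside $\cS'$, the set $\{d\geq t\}$ is a quadrant with corner in $\cS'$. By Lemma \ref{lem:acyc}, the map $\bH(0)\to H(\bL_{\{d\geq t\}})$ is onto. So $\bH^{<t}(s,0)$ injects into $\bH(0)$. The barcode therefore consists of one infinite bar in each degree $2n\geq0$, which starts at $c_n$.

The Euler characteristic of $H(\bL_{\{\ell\}})$ is $\sum_I(-1)^{|I|+1}\chi(\ell,I)$. By \cite[Theorem 11.4.6]{N22}, this is the coefficient of ${\bf t}^\ell$ in $\prod_i(1-{\bf t}^{E_i^*})^{\kappa_i-2}$, where $\kappa_i$ is the valency. Hence
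$$\sum_{n\geq0}T^{c_n}=\prod_i(1-T^{s_i})^{\kappa_i-2}.$$

We evaluate this product by (\ref{eq:coef}). The inner vertices of the leg have valency two, and $v_2$ contributes $1/(1-T^{\theta_0})$. At the vertices of the minimal embedded resolution the exponents $s_i$ are the multiplicities of the equation of $C$, and the valencies count the arrow. By A'Campo's formula and \cite{CDG}, their product is $\sum_{\nu\in\cS_C}T^\nu$. So the $c_n$ are the numbers $\nu+j\theta_0$ with $\nu\in\cS_C$ and $j\geq0$, listed in order with multiplicities.

For each $n$ this number tends to $N_n$ as $\theta_0\to\theta$. By Theorem \ref{th:knot}, the barcode of the knot filtration has one infinite bar in degree $2n$, starting at $N_n$, and no other bar of positive length. For the forms constructed above, $\cF$ takes its values in the discrete set $\Z_{\geq0}+\Z_{\geq0}\theta$. This determines the groups at every level $t$. \qed

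\subsection{Examples}

\begin{example}
Let $\Gamma$ be a single $(-1)$--vertex and $s=E^*$. Then $\lambda_s$ is the standard form on $S^3$, and $\chi(lE)=l(l+1)/2$. Formula (\ref{eq:spec}) gives $0,1,1,2,2,2,\dots$, the ECH capacities of the ball \cite{H11}.

For any $\Gamma$ and any interior $s$, the contact volume of $\lambda_s$ is $\sum_in_is_i=-(s,s)$. Formula (\ref{eq:spec}) gives $c_n^2/2n\to-(s,s)$. So the quadratic exponents in N\'emethi's theta series express the ECH Weyl law \cite{CGHR}.
\end{example}

\begin{example}
Let $M=\Sigma(2,3,7)$, and let $s$ be the dual of the central curve. By the computation in \cite[\S5.5]{N23} all the bars are infinite. Those of degree $0$ start at $0$ and at $6$, the bar of degree $2$ starts at $12$, and that of degree $4$ at $14$. These are the four smallest actions of orbit sets of the Seifert flow with period $42$, whose exceptional orbits have periods $6$, $14$ and $21$.
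\end{example}

\begin{example}
The branch $(t^4,t^6+t^7)$ has two Puiseux pairs, $\cS_C=\langle4,6,13\rangle$ and $m_C=26$. For an irrational $\theta\in(26,27)$ the sequence $N_n$ is
$$0,\ 4,\ 6,\ 8,\ 10,\ 12,\ 13,\ 14,\ 16,\ 17,\ 18,\ \dots,\ 26,\ \theta,\ 27,\ \dots .$$
\end{example}

\begin{remark}
One case of the comparison remains open. If $\Gamma$ is not rational and several $n_i$ are positive, we have not identified the intermediate pages, nor the finitely many remaining terms of $E^\infty$. In that case $\{d<t\}$ is not a box, and the isomorphisms of the Box Theorem are not known to be compatible for different boxes. We expect that Theorem \ref{th:main}(b) holds for every $\Gamma$.
\end{remark}

\end{document}
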